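\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kB}{\mathcal{B}}
\newcommand{\kD}{\mathcal{D}}
\newcommand{\kR}{\mathcal{R}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\br}[1]{\langle #1\rangle}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\title[Tightness of the maximum of the 2D directed polymer]{Tightness of the maximum of the two dimensional Gaussian directed polymer in the subcritical regime}
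\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a tight error, the maximum $\phi_N^*$ of the rescaled log-partition function of the two dimensional subcritical Gaussian directed polymer over a $\sqrt N\times\sqrt N$ box. The leading term, of order $\log N$, was found by Cosco, Nakajima and Zeitouni. It is followed by explicit terms of orders $(\log N)^{1/2}$, $(\log N)^{1/3}$ and $\log\log N$. The last two agree with those of a branching Brownian motion with decreasing variance, while the first records an interaction between three replicas. We also find the right tail of $\phi_N^*$ up to a constant factor.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the highest peak of the partition function of the two dimensional directed polymer, viewed as a function of the starting point. We first recall the setting.

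\subsection{Model and background}
Let $(\omega(i,x))_{i\in\mathbb N,x\in\mathbb Z^2}$ be independent standard Gaussian variables, with law $\P$. Let $(S_n)$ be simple random walk on $\mathbb Z^2$, with transition probabilities $p_n$ and expectation ${\rm E}_x$. Fix $\hat\beta\in(0,1)$ and set
\[
R_N:=\sum_{n=1}^Np_{2n}(0),\qquad \beta_N:=\frac{\hat\beta}{\sqrt{R_N}},\qquad
Z_N(x):={\rm E}_x\Big[e^{\sum_{i=1}^N\{\beta_N\omega(i,S_i)-\beta_N^2/2\}}\Big].
\]
Caravenna, Sun and Zygouras \cite{CSZ17,CSZ20} proved that $\log Z_N(0)$ is asymptotically normal, with mean $-\lambda^2/2$ and variance $\lambda^2:=-\log(1-\hat\beta^2)$. They also proved that the field
\[
\phi_N(x):=\sqrt{\log N}\,\log Z_N([x\sqrt N]),
\]
once centered, converges as a random distribution to a log-correlated Gaussian field.

The maximum $\phi_N^*:=\sup_{x\in[-1,1]^2}\phi_N(x)$ was studied by Cosco, Nakajima and Zeitouni \cite{CNZ}. Using the moment bounds of \cite{CN}, they showed that in probability
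\begin{equation}\label{eq:CNZ}
\frac{\phi_N^*}{\log N}\to\bar\sigma^*:=\sqrt2\int_0^1\sigma(s)\,ds,\qquad \sigma(s):=\sqrt{\frac{\hat\beta^2}{1-\hat\beta^2s}} .
\end{equation}
They recently extended \eqref{eq:CNZ} to the critical window, where the limit is $2\sqrt2$ \cite{CNZ2}. To our knowledge, nothing beyond the leading order was known.

The constant $\bar\sigma^*$ is the speed of a branching Brownian motion whose variance decreases in time \cite{FZ}. For that model, Maillard and Zeitouni \cite{MZ} located the maximum up to a tight error; see also \cite{Mallein}. Our purpose is to reach the same precision for the polymer.

\subsection{Main results}
Let $-\alpha=-2.338\ldots$ be the largest zero of the Airy function $\Ai$. With $L:=\log N$, set
\begin{equation}\label{eq:mN}
m_N:=\bar\sigma^*L+\Big(2\log\frac43-\frac12\Big)\lambda^2L^{1/2}
-\frac{3\alpha}{2^{1/6}}\big(\sigma(1)^{1/3}-\hat\beta^{1/3}\big)L^{1/3}-\frac{\hat\beta}{\sqrt2}\log L .
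\end{equation}

\begin{thm}\label{thm:main}
For every $\hat\beta\in(0,1)$, the sequence $\phi_N^*-m_N$ is tight. More precisely, there is $C=C(\hat\beta)$ such that for all large $N$ we have $\E|\phi_N^*-m_N|\le C$,
\begin{equation}\label{eq:right}
C^{-1}Ke^{-\sqrt2K/\sigma(1)}\le\P(\phi_N^*\ge m_N+K)\le CKe^{-\sqrt2K/\sigma(1)},\qquad 1\le K\le L^{1/3},
\end{equation}
and
\begin{equation}\label{eq:left}
\P(\phi_N^*\le m_N-K)\le Ce^{-K^2/C},\qquad K\ge0 .
\end{equation}
\end{thm}

The last two terms of \eqref{eq:mN} are those given by the formula of \cite{MZ} for the variance profile in \eqref{eq:CNZ}. The term of order $L^{1/2}$ has no counterpart there. A Gaussian approximation would predict the coefficient $-\lambda^2/2$, coming from the mean of $\log Z_N$. The third cumulant adds $2\lambda^2\log\frac43$, and this changes the sign, since $2\log\frac43-\frac12=0.075\ldots$. In terms of replicas, the addition comes from the correlation between the collisions of two pairs of walks that have one walk in common. The same mechanism is behind the threshold for the independence of collision times found by Liu \cite{Liu}.

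We do not prove that $\phi_N^*-m_N$ converges in law. For the branching Brownian motion, \cite{MZ} obtains convergence after a further bounded shift, which is not explicit.

\subsection{Notation}
Constants $c,C>0$ depend only on $\hat\beta$ and may change from line to line, and $N$ is always large. We write
\[
\beta:=\beta_N,\quad \ell:=\pi R_N=L+O(1),\quad \eps:=\ell^{-1/2},\quad \kappa:=\log\tfrac43,\quad \eta:=\tfrac1{20},
\]
so that $\ell\beta^2=\pi\hat\beta^2$. For functions on the lattice, $P_nf:=p_n*f$, $(f,g):=\sum_yf(y)g(y)$ and $\|f\|^2:=(f,f)$. Set
\[
[y]_n:=1+\frac{|y|}{\sqrt n},\qquad w_n(y):=n^{-1}[y]_n^{-q},\qquad \bar p_s(y):=\frac2{\pi s}e^{-|y|^2/s}.
\]
The exponent $q$ can be taken arbitrarily large at the price of larger constants, so powers of $[y]_n$ are absorbed in $w_n(y)$. For a continuous martingale $M$ we write $\br M$ for its bracket and $\kE(M):=e^{M-\br M/2}$.

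Finally, $\Lambda$ is the set of even sites of a lattice square that contains the origin and has side between $\sqrt N$ and $3\sqrt N$. Odd sites are handled by a translation.

\subsection{Outline of the proof}
We reveal the disorder continuously, from time $N$ down to time $1$, and measure time by a logarithmic clock $k\in[0,\ell]$. A decomposition of this kind appears in \cite{DG}. Each starting point $x$ then carries a continuous semimartingale $X_k(x)$, which ends at $\sqrt\ell\log Z_N(x)$ and whose bracket is a replica overlap.

The first step is a Harnack inequality that holds with overwhelming probability at all points and scales simultaneously (Proposition \ref{prop:harnack}). It rests on a bound for moments of order $c\log N$, and is proved in Appendix \ref{app:A}.

The second step, Proposition \ref{prop:bracket}, writes the bracket of $X(x)$ as the sum of a deterministic function, a second martingale multiplied by $\eps$, and a bounded error. We obtain this from It\^o's formula for a quadratic form built on the Green function, a device used by Carmona and Hu \cite{CH} to study localization. The covariation of the two martingales produces $\log\frac43$.

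These steps give a change of measure that is exact up to constant factors (Lemma \ref{lem:tilt}). We then use first and second moments under a barrier, following \cite{Bramson,MZ}. The Brownian estimates of \cite{MZ} do not apply directly because our brackets are random, and Appendix \ref{app:B} provides replacements. The second moment method gives a probability bounded away from zero, and Ehrhard's inequality turns this into \eqref{eq:left}.

\section{Preliminaries}
\subsection{Revealing the disorder}
The law of $(Z_N(x))_{x\in\Lambda}$ is unchanged if $\mathbb Z^2$ is replaced by the torus of side $2N^2$. We work on this torus, and $|y|$ denotes the distance to the origin. Let $B_t(y)$ be independent Brownian motions with filtration $(\kF_t)$, and put $\omega(n,y):=B_{N-n+1}(y)-B_{N-n}(y)$.

Let $n_t:=N-\fl t$, and call $y$ \emph{active} at time $t$ if $y_1+y_2+n_t$ is even. For $t\le0$, let $u_t$ be the indicator of the active sites. For integers $0\le i<N$, let
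\[
u_t:=u_i\,e^{\beta(B_t-B_i)-\beta^2(t-i)/2}\quad(i\le t<i+1),\qquad u_{i+1}:=P_1u_{(i+1)-}.
\]
Then $u_N(x)=Z_N(x)$ for even $x$. For an integer $i\le N$, a site $y$ active at time $i$, and $0\le t<i$, put $m=i-\fl t$ and
\[
\sZ_t^{i,y}:=\E[u_i(y)\mid\kF_t]=P_mu_t(y),\qquad \nu_t^{i,y}:=p_m(\cdot-y)\,u_t/\sZ_t^{i,y}.
\]
The martingale $\sZ^{i,y}$ is continuous, starts from $1$, and satisfies
\begin{equation}\label{eq:logZ}
d\log\sZ^{i,y}=\beta(\nu^{i,y},dB)-\tfrac12\beta^2\|\nu^{i,y}\|^2dt .
\end{equation}
Let $g$ be a deterministic function and let $t_0\le t$ with $t_0$ an integer. Write $m=\fl t-\fl s$. It\^o's formula for $s\mapsto(g,(P_mu_s)^2)$ gives
\begin{equation}\label{eq:duhamel}
\begin{split}
(g,u_t^2)=\big(g,(P_{\fl t-t_0}u_{t_0})^2\big)&+\beta^2\int_{t_0}^t(p_m^2*g,u_s^2)\,ds\\
&+2\beta\int_{t_0}^t\big(u_sP_m(gP_mu_s),dB_s\big),
\end{split}
\end{equation}
where the integrals run only over $s\ge0$. Two applications of the Cauchy--Schwarz inequality give
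\begin{equation}\label{eq:CS}
\|uP_m(gP_mu)\|^2\le\max_y (P_m|g|)(y)\cdot\big(|g|,(P_m(u^2))^2\big).
\end{equation}

The logarithmic clock is defined by
\[
\kR_t:=\int_t^Np_{2n_s}(0)\,ds,\qquad k(t):=\ell-\pi\kR_t\in[0,\ell].
\]
At $k=k(t)$ we have $n_t\asymp e^{\ell-k}$ and $dk/dt\asymp1/n_t$. We set
\[
X_k(x):=\sqrt\ell\,\log\sZ_t^{N,x},\qquad \rho_t:=(1-\beta^2\kR_t)^{-1},\qquad \sigma_k:=\sigma(1-k/\ell)=\hat\beta\sqrt{\rho_t}.
\]

\subsection{Technical lemmas}
The local limit theorem and the Gaussian upper bound for $p_n$ \cite[Chapter 2]{LL} give, for $y_1+y_2+n$ even,
\begin{equation}\label{eq:llt}
p_n(y)=\bar p_n(y)+O(n^{-1/2}w_n(y)),\qquad \|p_n\|^2=p_{2n}(0)=\frac{1+O(1/n)}{\pi n}.
\end{equation}
Hence, for $0\le m\le n/2$ and $z_1+z_2+m$ even,
\begin{equation}\label{eq:smooth}
|p_{n-m}(y-z)-p_n(y)|\le C\sqrt{(m+|z|^2)/n}\;[z]_n^C\,w_n(y).
\end{equation}

We use three further known results. For a continuous martingale started from $0$ and $p\ge2$, one has $\|M_t\|_{L^p}\le C\sqrt p\,\|\br M_t\|_{L^{p/2}}^{1/2}$ with $C$ universal \cite{CK}. The other two concern a convex Lipschitz function $F$ of a standard Gaussian vector. By Ehrhard's inequality \cite{Ehr},
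\begin{equation}\label{eq:ehrhard}
s\mapsto\Phi^{-1}(\P(F\le s))\quad\text{is concave},
\end{equation}
where $\Phi$ is the normal distribution function. By a theorem of Chen \cite[Theorem 1]{Chen}, $p\mapsto p^{-1}\log\E e^{pF}$ is convex on $\mathbb R$. Consequently,
\begin{equation}\label{eq:chen}
\E e^F=1\quad\Longrightarrow\quad \E e^{-pF}\le(\E e^{2F})^{p(p+1)/2}\quad\text{for all }p>0 .
\end{equation}
This consequence was applied to polymers in \cite{LX,CNZ2}.

\subsection{A Harnack inequality}
The next proposition is proved in Appendix \ref{app:A}.

\begin{prop}\label{prop:harnack}
With probability at least $1-N^{-21}$ the following holds. For all $0\le t<N$, $1\le n\le n_t$, $0\le r\le n$, all $x$ active at time $\fl t+n$, and all $y$,
\begin{equation}\label{eq:harnack}
P_r(u_t^2)(y)\le C\Big(\frac n{r+1}\Big)^{\eta}\,[y-x]_n^2\,\big(P_nu_t(x)\big)^2 .
\end{equation}
\end{prop}

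\begin{cor}\label{cor:H}
There is an event $\kH$ with $\P(\kH)\ge1-N^{-20}$ on which \eqref{eq:harnack} and the following bounds hold for all values of the parameters. Here $m=i-\fl t$.
\begin{gather}
(w_m(\cdot-y),u_t^2)\le C(\sZ_t^{i,y})^2,\qquad c/m\le\|\nu_t^{i,y}\|^2\le C/m,\label{eq:H1}\\
\|\nu_t^{i,y}-\nu_t^{i',y'}\|^2\le C\Delta/m^2\quad\text{if }\Delta:=|i-i'|+|y-y'|^2\le m/2,\label{eq:H2}\\
|\log(\sZ_t^{N,x}/\sZ_s^{N,x})|\le C\sqrt{(n_s-n_t+1)/n_t}\quad\text{if }s\le t,\ n_s\le2n_t.\label{eq:H3}
\end{gather}
\end{cor}
\begin{proof}
Since $w_m\le CP_mw_m$, the upper bounds in \eqref{eq:H1} follow from \eqref{eq:harnack} with $r=n=m$. By Cauchy--Schwarz, the probability measure $\nu_t^{i,y}$ gives mass at least $1/2$ to the ball of radius $C\sqrt m$ around $y$, which yields the lower bound.

For \eqref{eq:H2}, write $\nu-\nu'=(p-p')u_t/\sZ+(\sZ'/\sZ-1)\nu'$, where $p,p'$ are the two kernels, and apply \eqref{eq:smooth} and \eqref{eq:H1}.

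By \eqref{eq:H1}, the bracket of $\log\sZ^{N,x}$ grows by at most $C(n_s-n_t+1)/(\ell n_t)$ on $[\fl s,\fl t+1]$. So \eqref{eq:H3} follows from \eqref{eq:logZ}, the exponential martingale inequality and a union bound.
\end{proof}

\section{The quadratic variation}
The goal of this section is the following description of the processes $X(x)$. They are indexed by the clock $k$.

\begin{prop}\label{prop:bracket}
There are a stopping time $\tau$ with $\P(\tau\le\ell)\le N^{-10}$ and continuous local martingales $M=M^x$, $V=V^x$, $x\in\Lambda$, started from $0$, with the following properties up to time $\tau$. Write $d\br M=a\,dk$ and $d\br{M,V}=\tilde a\,dk$.
\begin{enumerate}
\item[(a)] $dX(x)=dM-\frac12\eps a\,dk$, $\;c\le a\le C$, and $d\br V\le C\,dk$.
\item[(b)] $\big|\int_0^k(a/\sigma^2-1)-\eps V_k\big|\le C$.
\item[(c)] $\int_0^k\big((a-\sigma^2)^2+(\tilde a-2\kappa\sigma^2)^2\big)\le C$.
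\item[(d)] Let $x\ne x'$ and $d_k:=|x-x'|e^{(k-\ell)/2}$. Then $d\br{M^x-M^{x'}}\le Cd_k^2\,dk$. The covariation of $M^x$ or $V^x$ with $M^{x'}$ or $V^{x'}$ has density at most $C/d_k$ in absolute value.
\end{enumerate}
\end{prop}

Until the end of the section all pathwise bounds are stated on $\kH$. We take $x=0$ and write $n=n_t$, $\sZ_t=\sZ_t^{N,0}$, $\nu_t=\nu_t^{N,0}$, $v_t=u_t/\sZ_t$ and $I_t=\|\nu_t\|^2$.

\subsection{Small processes}
Call a process $(e_t)_{0\le t<N}$ \emph{small} if for some $C$,
\[
\P\Big(\kH,\ \int_0^Ne_t^2\,dk(t)>C\Big)\le CN^{-20}.
\]
Sums of small processes are small. So are $\beta$, $n_t^{-1/3}$ and $\mathbf 1_{t\le N/2+1}$.

A \emph{local increment at $t$} is the value at time $t$ of a continuous local martingale that starts from $0$ and has the following property on $\kH$. For each integer $i\ge0$, its bracket grows by at most $Ce^{-i}/\ell$ while the clock is in $[k(t)-i-1,k(t)-i]$.

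\begin{lem}\label{lem:small}
Let $e_t=\sum_\iota c_{t,\iota}|\zeta_{t,\iota}|$, where the $\zeta_{t,\iota}$ are local increments at $t$ and the $c_{t,\iota}\ge0$ are deterministic with $\sum_\iota c_{t,\iota}\le C$. Then $e$ is small.
\end{lem}
\begin{proof}
Stop each martingale when one of its bracket bounds is about to fail. This changes nothing on $\kH$. Fix $\vartheta\in[0,1)$, and for each integer $0\le j\le\ell-\vartheta$ choose a local increment $\zeta_j$ at clock time $\vartheta+j$. For $\mathsf g=(\mathsf g_j)$, the martingale ending at $\sum_j\mathsf g_j\zeta_j$ has bracket at most
\[
\frac C\ell\sum_i\Big(\sum_{j\ge i}|\mathsf g_j|e^{-(j-i)/2}\Big)^2\le\frac C\ell|\mathsf g|^2 .
\]
Take for $\mathsf g$ an independent standard Gaussian vector. For $c$ small,
\[
\E e^{c^2\ell\sum\zeta_j^2/2}=\E e^{c\sqrt\ell\sum\mathsf g_j\zeta_j}\le\E e^{Cc^2|\mathsf g|^2}\le2^{\ell+1}.
\]
Now $\int e_t^2\,dk$ is at most $C$ times a deterministic average of such sums $\sum\zeta_j^2$. By Jensen's inequality, $\E\exp(c\ell\int e_t^2\,dk)\le2^{\ell+1}$ for a smaller $c$. We conclude by Markov's inequality.
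\end{proof}

\begin{lem}\label{lem:osc}
Let $1\le n'\le n$ and let $z$ be active at time $N-n'$. Put $(t',r)=(t,n-n')$ if $n'<n$, and $(t',r)=(\fl t-n,n)$ if $n'=n\le\fl t$. There is a local increment $\zeta$ at $t$ such that
\[
\big|P_ru_{t'}(z)/\sZ_t-1\big|\le C\sqrt{n'/n}\,(n/r)^\eta\,[z]_{n'}^2\,(|\zeta|+\beta).
\]
\end{lem}
\begin{proof}
Let $\xi=\log\sZ_{t'}^{N-n',z}-\log\sZ_t$, $\Delta=n'+|z|^2$ and $\nu_s'=\nu_s^{N-n',z}\mathbf 1_{s\le t'}$. While the clock is in $[k(t)-i-1,k(t)-i]$ we have $n_s\asymp e^in$. Over this period, \eqref{eq:H1} gives $\int(\|\nu_s\|^2+\|\nu'_s\|^2)ds\le C\log(2n/r)$. Using \eqref{eq:H2} when $n_s>2\Delta$, we get over the same period
\[
\int\|\nu_s-\nu_s'\|^2ds\le Ce^{-i}(\Delta/n)\log(2n/r).
\]
By \eqref{eq:logZ}, and Cauchy--Schwarz for the drift, $|\xi|\le C\sqrt{\Delta/n}\,\log(2n/r)(|\zeta|+\beta)$ for a local increment $\zeta$. Finally $|e^\xi-1|\le|\xi|(1+e^\xi)$, and $e^\xi\le C(n/r)^{\eta/2}[z]_n$ by \eqref{eq:harnack} and \eqref{eq:H3}.
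\end{proof}

\subsection{Weighted overlaps}
\begin{lem}\label{lem:overlap}
Let $\varphi$ be a fixed Schwartz function on $\mathbb R^2$, and put $g_n(y)=n^{-1}\varphi(y/\sqrt n)$ and $\bar\varphi=\frac12\int\varphi$. Then $e_t:=(g_n,v_t^2)-\rho_t\bar\varphi$ is small.
\end{lem}
\begin{proof}
By \eqref{eq:H1}, $e_t$ is bounded. For $t>N/2+1$, apply \eqref{eq:duhamel} with $g=g_n$ and $t_0=\fl t-n$, and divide by $\sZ_t^2$. We examine the three terms.

The sum of $g_n$ over the active sites is $\bar\varphi+O(n^{-1/2})$. So by Lemmas \ref{lem:osc} and \ref{lem:small}, the first term differs from $\bar\varphi$ by a small process.

By \eqref{eq:CS}, \eqref{eq:harnack} and \eqref{eq:H3}, the stochastic integral divided by $\sZ_{t_0}^2$ has bracket at most
\[
C\beta^2n^{-1}\sum_{m\le n}(n/(m+1))^{2\eta}\le C/\ell .
\]
It is thus a local increment at $t$. Since $\sZ_{t_0}\asymp\sZ_t$, the third term is small.

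In the second term, $n_s=n+m$ and $p_m^2*g_n=p_{2m}(0)\big(g_{n_s}+O(\sqrt{m/n}\,w_n)\big)$. By \eqref{eq:H3}, $\sZ_s^2/\sZ_t^2=1+O(\sqrt{(m+1)/n})$. Also $\rho_s=\rho_t+O(\beta^2)$. The second term therefore equals
\[
\beta^2\kR_t\rho_t\bar\varphi+\beta^2\int_{t_0}^tp_{2m}(0)e_s\,ds+O(\beta^2).
\]

Since $1+\beta^2\kR_t\rho_t=\rho_t$, we obtain $|e|\le\mathcal T|e|+e'$ with $e'$ small. Here
\[
\mathcal Tf(t):=\mathbf 1_{t>N/2+1}\;\beta^2\int_{t_0}^tp_{2m}(0)f(s)\,ds .
\]
Relative to the measure $dk$, the row sums of $\mathcal T$ are at most $\beta^2(1+R_N)$. Its column sums are at most $\beta^2\sum_{m\le n_s/2}p_{2m}(0)(1+Cm/n_s)$. Both are at most $\hat\beta^2+o(1)$, and by Schur's test so is the norm of $\mathcal T$ on $L^2(dk)$. As $\hat\beta<1$, the process $e$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bracket}}
Set $dM=\sqrt\ell\beta(\nu,dB)$, so that $a=\hat\beta^2I_t/p_{2n}(0)$. The assertions on $M$ in (a) follow from \eqref{eq:logZ} and \eqref{eq:H1}.

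\emph{Step 1: a corrector.} In integrals over $t'\in[t,N)$, write $n'=n_{t'}$, $r=n-n'$ and $\sv=P_rv_t(z)$. Define
\begin{align*}
\Psi_t&:=\int_t^N\sum_zp_{n'}(z)^2(\sv^2-1)\,dt',\\
D_t(y)&:=v_t(y)\int_t^N\sum_zp_{n'}(z)^2\,\sv\,\big[p_r(y-z)-\sv p_n(y)\big]dt',\\
\Gamma_t(y)&:=\int_t^N\sum_zp_{n'}(z)^2p_r(y-z)^2\,dt',
\end{align*}
where $z$ runs over the sites active at time $t'$. We claim that
\begin{equation}\label{eq:PsiD}
|\Psi_t|\le C,\qquad|D_t|\le Cw_nv_t,\qquad\Gamma_t=2\kR_tp_n^2+O(w_n^2).
\end{equation}
For $n'\le n/2$, \eqref{eq:smooth} and \eqref{eq:H1} bound both $|\sv-1|$ and $|p_r(y-z)-p_n(y)|/w_n(y)$ by $C\sqrt{n'/n}\,[z]_{n'}^C$. Moreover $\sum_{n'\le n}p_{2n'}(0)\sqrt{n'/n}\le C$. For $n'>n/2$, use $p_{n'}^2\le Cw_n/n$ and $\sv\le C(n/(r+1))^{\eta/2}[z]_n$. This proves the first two bounds. For the third, the range $n'\le n/2$ contributes $\kR_tp_n^2+O(w_n^2)$ by \eqref{eq:smooth}. The other range contributes the same, as one sees by exchanging the two kernels.

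We have $\sZ_t^2(\Psi_t+\kR_t)=\int_t^N\sum_zp_{n'}(z)^2\,\E[u_{t'}(z)\mid\kF_t]^2dt'$. The drift of this process is $\sZ_t^2(-I_t+\beta^2(\Gamma_t,v_t^2))$. Dividing by $\sZ_t^2$, It\^o's formula gives
\[
d(\Psi+\kR)=-I\,dt+2\beta(D,dB)+\beta^2\big[(\Gamma,v^2)-(\Psi+\kR)I-4(\nu,D)\big]dt .
\]
By \eqref{eq:PsiD} and \eqref{eq:H1}, the expression in square brackets is $\kR I+O(1/n)$. Set $dV:=2\pi\sqrt\ell\beta(D,dB)$. Since $\pi(1-\beta^2\kR)I\,dt=(a/\sigma^2)\,dk$, we obtain
\[
(a/\sigma^2-1)\,dk=\eps\,dV-\pi\,d\Psi+O(1/\ell)\,dk .
\]
This proves (b).

The integrands of $M^x$ and $V^x$ are both $O(w_n(\cdot-x)u_t/\sZ_t^{N,x})$. With \eqref{eq:H1} this gives $d\br V\le C\,dk$. It also gives the bound on covariations in (d), by Cauchy--Schwarz and $[x-x']_n\le[y-x]_n[y-x']_n$. The first bound in (d) is \eqref{eq:H2}, or \eqref{eq:H1} if $|x-x'|^2>n/2$.

\emph{Step 2: proof of (c).} Note that $\frac12\int\bar p_s\bar p_{s'}=\frac2{\pi(s+s')}$. By \eqref{eq:llt} and Lemma \ref{lem:overlap} with $\varphi=\bar p_1^2$, the process $nI_t-\rho_t/\pi$ is small. Hence so is $a-\sigma^2$.

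Next, $\tilde a=2\pi\hat\beta^2(\nu,D)/p_{2n}(0)$. Let
\[
\bar D_t(y):=\int_t^N\sum_zp_{n'}(z)^2[p_r(y-z)-p_n(y)]\,dt'.
\]
The integrands in $D_t/v_t$ and $\bar D_t$ differ by $p_{n'}(z)^2[(\sv-1)p_r(y-z)-(\sv^2-1)p_n(y)]$. By \eqref{eq:harnack},
\[
n\big|(\nu,D)-(p_n\bar D,v^2)\big|\le C\sum_{n'\le n}\sum_zp_{n'}(z)^2\Big(\frac n{r+1}\Big)^\eta[z]_n^2\,|\sv-1| .
\]
The term $n'=n$ is $O(n^{2\eta-1})$. The remaining sum is small by Lemmas \ref{lem:osc} and \ref{lem:small}, because $\sum_{n'<n}(nn')^{-1/2}(n/(n-n'))^{2\eta}\le C$.

By \eqref{eq:llt}, $p_{n'}^2/p_{2n'}(0)=\bar p_{n'/2}+O(n'^{-1/2}w_{n'})$ on sites of the right parity. It follows that, on active sites,
\[
p_{n'}^2*p_r=p_{2n'}(0)\big(\bar p_{n-n'/2}+O(n^{-1/2}w_n)\big).
\]
To see this, first replace the factor with the longer time by its Gaussian approximation and subtract the value of that Gaussian at $y$. What remains has gradient $O(n^{-1/2}w_n)$, so replacing the other factor by a Gaussian, and the sum by an integral, costs the same error. Summing over $n'$, we get on active sites
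\[
\bar D_t(y)=n^{-1}\mathfrak d(y/\sqrt n)+O(n^{-1/3}w_n(y)),\qquad \mathfrak d:=\int_0^1(\bar p_{1-s/2}-\bar p_1)\frac{ds}{\pi s}.
\]
We apply Lemma \ref{lem:overlap} to $\varphi=\bar p_1\mathfrak d$, for which
\[
\bar\varphi=\int_0^1\Big(\frac2{\pi(2-s/2)}-\frac1\pi\Big)\frac{ds}{\pi s}=\frac1{\pi^2}\int_0^1\frac{ds}{4-s}=\frac\kappa{\pi^2}.
\]
Thus $n(\nu,D)-\kappa\rho_t/\pi^2$ is small, and so is $\tilde a-2\kappa\sigma^2$.

By translation invariance and a union bound over $x\in\Lambda$, properties (a)--(d) hold on $[0,\ell]$ with probability at least $1-N^{-10}$. They involve only adapted processes. Let $\tau$ be the first time at which one of them fails, with $\tau=\infty$ if none does. \qed

\section{Barrier estimates}
From now on the filtration is indexed by $k$, and $M^x,V^x$ are stopped at $\tau$.

\subsection{The barrier and the change of measure}
Let $h_*\ge3$ be a large constant, fixed in Lemma \ref{lem:ballot}. Put $h_k:=\ell-k+h_*$ and
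\begin{gather*}
\mu_k:=\Big(\frac{\sqrt2}{\ell\sigma_k}\Big)^{1/3},\qquad
\gamma_k:=\frac\alpha2\sigma_k^2\mu_k^2+\frac32\Big(\frac1{h_k}-\frac1{h_k+\ell^{2/3}}\Big),\\
\theta_k:=\frac{\sqrt2}{\sigma_k}\Big(1-\frac{\gamma_k}2\Big)-4\kappa\eps,\qquad
b_k:=\int_0^k\Big[\sqrt2\sigma\Big(1-\frac\gamma2\Big)+\Big(2\kappa-\frac12\Big)\eps\sigma^2\Big].
\end{gather*}
Since $\sigma'(s)=\sigma(s)^3/2$, we have $\int_0^1\sigma(s)^2ds=\lambda^2$ and $\int_0^1\sigma(s)^{7/3}ds=6(\sigma(1)^{1/3}-\hat\beta^{1/3})$. Hence
\begin{equation}\label{eq:bm}
b_\ell=m_N+O(1),\qquad\theta_0=\sqrt2/\sigma(1)+O(\eps).
\end{equation}
Let $\delta:=\min\{1,1/(2\sigma(1))\}$, so that $\theta\ge2\delta$. Differentiating, we find, with constants independent of $h_*$,
\begin{equation}\label{eq:theta}
\theta'\ge-Ch^{-2},\qquad|\theta'-\tfrac12\sigma^2\mu^3|\le C(h\wedge\ell^{2/3})^{-2},\qquad\int_0^\ell(|\theta'|+\gamma^2)\le C.
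\end{equation}

For $K\ge1$ and $x\in\Lambda$, the distance to the barrier is $y_k=y_k^x:=b_k+K-X_k(x)$. Define
\[
H=H^x:=\int\theta\,dM+\frac\eps2\int\theta^2\sigma^2dV,\qquad\hat M=\hat M^x:=M+\eps\int\theta\sigma^2dV.
\]

\begin{lem}\label{lem:tilt}
For $k\le\tau\wedge\ell$,
\begin{gather}
\log\kE(H)_k=k-\int_0^k\gamma-\int_0^k\theta\,dy+O(1),\label{eq:tilt1}\\
y_k=K-\hat M_k+\br{\hat M,H}_k+O(1).\label{eq:tilt2}
\end{gather}
Moreover $d\br{\hat M}=\hat a\,dk$ with $c\le\hat a\le C$ and $\int_0^k(\hat a-\sigma^2)^2\le C$, and $\br H_k\le2\ell+C\sqrt\ell$.
\end{lem}
\begin{proof}
Let $f$ be deterministic, with bounded supremum and total variation. Proposition \ref{prop:bracket}(b) and integration by parts give
\[
\int fa=\int f\sigma^2+\eps\int f\sigma^2dV+O(1).
\]
Part (c) and Cauchy--Schwarz give
\[
\eps\int fa=\eps\int f\sigma^2+O(1),\qquad\eps\int f\tilde a=2\kappa\eps\int f\sigma^2+O(1).
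\]
Now $\br H=\int(\theta^2a+\eps\theta^3\sigma^2\tilde a)+O(1)$ and $\br{\hat M,H}=\int(\theta a+\frac32\eps\theta^2\sigma^2\tilde a)+O(1)$. Insert the previous formulas. The integrals against $V$ cancel, and we find
\[
\log\kE(H)=\int\theta\,dX-\int\mathcal K(\theta)+O(1),\qquad\hat M-\br{\hat M,H}=X-\int\mathcal K'(\theta)+O(1),
\]
where
\[
\mathcal K(\theta):=\tfrac12\theta^2\sigma^2+\eps\big(\kappa\theta^3\sigma^4-\tfrac12\theta\sigma^2\big).
\]
Our choice of $\theta$ and $b$ gives
\[
\mathcal K'(\theta)=b'+O(\gamma^2+\eps^2),\qquad\theta\mathcal K'(\theta)-\mathcal K(\theta)=1-\gamma+O(\gamma^2+\eps^2).
\]
These errors have bounded integrals, which proves \eqref{eq:tilt1} and \eqref{eq:tilt2}. The last assertions follow from $\hat a=a+O(\eps)$, $\theta^2\sigma^2\le2$ and Proposition \ref{prop:bracket}(c).
\end{proof}

\subsection{One and two point estimates}
Put $\chi(s):=(1+s)^{-3/2}+1/\ell$. For a path $Y$ on $[k_0,k_1]\subset[0,\ell]$, put
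\[
\sW(Y):=\exp\int_{k_0}^{k_1}\Big(\frac\alpha2\sigma^2\mu^2-\theta'Y\Big)dk .
\]
The following lemma is proved in Appendix \ref{app:B}.

\begin{lem}\label{lem:ballot}
Let $C_0\ge1$ and $d\in\{1,2\}$. Let $Y^1,\dots,Y^d$ be continuous martingales on $[k_0,k_1]$ with deterministic initial values in $[1,\infty)$ and brackets $\hat a^j\,dk$, where $1/C_0\le\hat a^j\le C_0$. Assume that an adapted process $e\le C_0$ with $\int e\le C_0$ dominates each $(\hat a^j-\sigma^2)^2$ and, if $d=2$, also $|d\br{Y^1,Y^2}/dk|$. If $h_*$ is large enough in terms of $C_0$ and $\hat\beta$, then
\begin{gather}
\big\|\sW(Y^j)e^{-\delta Y^j_{k_1}/2}\mathbf 1_{\min Y^j\ge0}\big\|_{L^4}\le e^{C\ell^{1/3}},\label{eq:crude}\\
E\prod_{j\le d}\Big(\sW(Y^j)e^{-\delta Y^j_{k_1}}\mathbf 1_{\min Y^j\ge1}\Big)\le C\prod_{j\le d}\Big(Y^j_{k_0}\,\chi(k_1-k_0)\Big).\label{eq:ballotU}
\end{gather}
If $[k_0,k_1]=[0,\ell]$ and $Y=Y^1$ starts in $[1,2\ell^{1/3}]$, then
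\begin{equation}\label{eq:ballotL}
E[\sW(Y);\ \min Y>0,\ Y_\ell\le C]\ge cY_0/\ell .
\end{equation}
The constants depend on $C_0$, $h_*$ and $\hat\beta$.
\end{lem}

For $j\in[0,\ell]$ and a large constant $C_1$, define
\[
\kB_j^x:=\{\tau>j,\ y_k^x\ge0\text{ for all }k\le j\},\qquad A_x:=\kB_\ell^x\cap\{y_\ell^x\le C_1\}.
\]
Let $q_j:=\chi(j)+\chi(\ell-j)$. The sum of $q_j$ over the integers in $[0,\ell]$ is bounded.

\begin{prop}\label{prop:barrier}
\begin{enumerate}
\item[(i)] Let $U$ be a continuous martingale with $U_0=0$ and $d\br U\le f_k^2\,dk$, where $f\ge0$ is deterministic and $\int(f+f^2)\le A$. Then
\[
\E\big[e^{U_\ell-(\theta_j+\delta)y_j^x};\kB_j^x\big]\le C(A)\,Ke^{-\theta_0K}e^{-j}q_j .
\]
\item[(ii)] If $|x-x'|\ge\frac12e^{(\ell-j)/2}$, then
\[
\P(A_x\cap A_{x'}\mid\kF_j)\le Ce^{-2(\ell-j)}F_j^xF_j^{x'},\qquad F_j^x:=(1+y_j^x)e^{-\theta_jy_j^x}\mathbf 1_{\kB_j^x}.
\]
\item[(iii)] If $C\le K\le2\ell^{1/3}$, then $\P(A_x)\ge cKe^{-\theta_0K}e^{-\ell}$.
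\end{enumerate}
\end{prop}
\begin{proof}
In each case we work on an interval $[k_0,k_1]$, conditionally on $\kF_{k_0}$. We use a measure $\Q$ of density $\kE(H+U)$, where $H$ is run only on $[k_0,k_1]$ and $U$ is a martingale whose covariations with $H$ and $\hat M$ have bounded total variation. Then $\kE(H+U)\asymp\kE(H)\kE(U)$.

By Girsanov's theorem, the process $Y$ defined by $dY=-d\hat M+d\br{\hat M,H+U}$ is a $\Q$-martingale. We continue it after $\tau$ by $\sigma$ times an independent Brownian motion. By Lemma \ref{lem:tilt} it satisfies the hypotheses of Lemma \ref{lem:ballot}, with $C_0$ independent of $h_*$.

By \eqref{eq:tilt2}, $Y-y$ stays within a bounded distance of its initial value up to time $\tau$. In (i) and (ii) we take $Y_{k_0}=y_{k_0}+C$, so that $y\ge0$ implies $Y\ge1$. In (iii) we take $Y_0=K-C$, so that $Y>0$ implies $y\ge0$. Integrating by parts in \eqref{eq:tilt1}, and integrating the second term of $\gamma$ explicitly, we get on $\{\tau>k_1\}$
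\begin{equation}\label{eq:density}
\frac1{\kE(H)}\asymp e^{-(k_1-k_0)}\,\frac{\chi(\ell-k_1)}{\chi(\ell-k_0)}\,e^{\theta_{k_1}y_{k_1}-\theta_{k_0}y_{k_0}}\,\sW(Y).
\end{equation}

(i) Take $[k_0,k_1]=[0,j]$ and the given $U$, for which $e^{U_\ell}\asymp\kE(U)_\ell$. By \eqref{eq:density} and \eqref{eq:ballotU}, the expectation is at most $CKe^{-\theta_0K}e^{-j}\ell\chi(j)\chi(\ell-j)$. This suffices, since $\ell\chi(j)\chi(\ell-j)\le Cq_j$.

(ii) Take $[k_0,k_1]=[j,\ell]$ and the density $\kE(H^x+H^{x'})$. By Proposition \ref{prop:bracket}(d), all covariations between the martingales attached to $x$ and those attached to $x'$ have density at most $Ce^{-(k-j)/2}$. So the construction applies to $x$ with $U=H^{x'}$, and to $x'$ with $U=H^x$. Use \eqref{eq:density} for both points, and then \eqref{eq:ballotU} with $d=2$. The factors $\chi(\ell-j)$ cancel.

(iii) Take $[k_0,k_1]=[0,\ell]$ and $U=0$. For $C_1$ large, \eqref{eq:density}, \eqref{eq:ballotL} and \eqref{eq:crude} give
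\[
\P(A_x)\ge ce^{-\ell-\theta_0K}\ell\,\Big(cK/\ell-e^{C\ell^{1/3}}\Q(\tau\le\ell)^{1/2}\Big).
\]
The bound on $\br H$ gives $\E\,\kE(H)_\ell^2\le N^{2+o(1)}$. Hence $\Q(\tau\le\ell)\le N^{-4+o(1)}$ by Cauchy--Schwarz, and the error term is negligible.
\end{proof}

\section{Upper bound}
We prove in this section that for all $K\ge1$,
\begin{equation}\label{eq:upper}
\P\big(\tau>\ell,\ \exists x\in\Lambda,\ \exists k\le\ell:\ X_k(x)\ge b_k+K\big)\le CKe^{-\theta_0K}.
\end{equation}

For each integer $j\in[0,\ell]$, divide $\Lambda$ into at most $Ce^j$ cells of diameter at most $Ce^{(\ell-j)/2}$, and mark one point in each cell. For a marked point $x$, let
\[
{\rm osc}:=\max_{x'\text{ in the cell}}\ \sup_{j\le k\le(j+1)\wedge\ell}\big(X_k(x')-X_j(x)\big),
\]
where the processes are stopped at $\tau$. On the event in \eqref{eq:upper}, consider the first time at which some point meets the barrier. Let $j$ be its integer part, and let $x$ be the marked point of the corresponding cell. Then $\kB_j^x$ holds and $y_j^x\le{\rm osc}+C$. With $\theta_*:=\max\theta+\delta$, it is thus enough to show that
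\begin{equation}\label{eq:cell}
\E\big[e^{\theta_*({\rm osc}-y_j^x)};\kB_j^x\big]\le CKe^{-\theta_0K}e^{-j}q_j ,
\end{equation}
and then to sum over the cells and over $j$.

Choose nested nets that increase from $\{x\}$ to the whole cell. The $i$-th net has at most $C4^i$ points, and each of its points $x'$ has a parent $x''$ in the previous net with $|x'-x''|\le C2^{-i}e^{(\ell-j)/2}$. For $i\ge1$, let $\mathcal U_i$ be the family of martingales $2^{i+1}\theta_*(M^{x'}-M^{x''})$, stopped at time $j+1$. Let $\mathcal U_0$ consist of the single martingale $2\theta_*\int\mathbf 1_{[j,j+1]}\,dM^x$.

By Proposition \ref{prop:bracket}(a),(d), all these martingales satisfy the hypothesis of Proposition \ref{prop:barrier}(i) with $f_k=Ce^{(k-j)/2}\mathbf 1_{k\le j+1}$. By the same bounds, the drifts of $X(x')$ and $X(x'')$ differ in total by at most $C2^{-i}$. Writing $U^*=\sup_kU_k\ge0$, we get
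\[
\theta_*\,{\rm osc}\le C+\sum_i2^{-i-1}\max_{U\in\mathcal U_i}U^*\le C+\sum_i2^{-i-1}\log\Big(\frac1{|\mathcal U_i|}\sum_{U\in\mathcal U_i}e^{U^*}\Big).
\]
By Jensen's inequality,
\[
e^{\theta_*{\rm osc}}\le C\sum_i\frac{2^{-i}}{|\mathcal U_i|}\sum_{U\in\mathcal U_i}e^{U^*}.
\]
Let $U^{(m)}$ be $U$ stopped when it reaches the level $m$. Then $e^{U^*}\le\sum_{m\ge0}e^{1-m}\exp(2U^{(m)}_\ell)$. Applying Proposition \ref{prop:barrier}(i) to each martingale $2U^{(m)}$ proves \eqref{eq:cell}, and hence \eqref{eq:upper}.

\section{Lower bound}
\subsection{The second moment}
Let $C\le K\le2\ell^{1/3}$ and $\mathcal N:=\sum_{x\in\Lambda}\mathbf 1_{A_x}$. By Proposition \ref{prop:barrier}(iii), $\E\mathcal N\ge cKe^{-\theta_0K}$. By part (i) with $j=\ell$ and $U=0$, $\E\mathcal N\le CKe^{-\theta_0K}$.

For $x\ne x'$, let $j\le\ell$ be the least nonnegative integer with $|x-x'|\ge\frac12e^{(\ell-j)/2}$. At most $Ce^{2\ell-j}$ pairs correspond to a given $j$. Since $\theta_j\ge2\delta$, we have $(F_j^x)^2\le Ce^{-(\theta_j+\delta)y_j^x}\mathbf 1_{\kB_j^x}$. Parts (ii) and (i), with Cauchy--Schwarz, give
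\[
\P(A_x\cap A_{x'})\le Ce^{-2(\ell-j)}\,Ke^{-\theta_0K}e^{-j}q_j .
\]
Summing over pairs, $\E\mathcal N^2\le CKe^{-\theta_0K}$. Therefore
\begin{equation}\label{eq:lower}
\P\Big(\max_{x\in\Lambda}X_\ell(x)\ge b_\ell+K-C_1\Big)\ge\frac{(\E\mathcal N)^2}{\E\mathcal N^2}\ge cKe^{-\theta_0K}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
Recall that $\sqrt L\log Z_N(x)=(1+O(1/L))X_\ell(x)$. The bounds \eqref{eq:right} follow from \eqref{eq:bm}, \eqref{eq:lower} and \eqref{eq:upper}, after shifting $K$ by a constant. For the upper bound we apply \eqref{eq:upper} to both parity classes and use $\P(\tau\le\ell)\le N^{-10}$.

The variable $\phi_N^*$ is a convex Lipschitz function of finitely many $\omega(i,x)$. By \eqref{eq:ehrhard}, $G(s):=\Phi^{-1}(\P(\phi_N^*\le m_N+s))$ is concave. By \eqref{eq:right}, there are constants $C_2,K_1$ with $G(0)\le C_2$ and $G(K_1)\ge C_2+1$. Concavity gives $G(-K)\le C_2-K/K_1$ for $K\ge0$, which is \eqref{eq:left}.

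Finally, $\E(\phi_N^*)_+^2\le CL\sum_x\E Z_N(x)\le CLN$, where the sum is over the box. So the event $\{\tau\le\ell\}$, for either parity class, contributes $o(1)$ to $\E(\phi_N^*-m_N)_+$. Integrating \eqref{eq:upper} and \eqref{eq:left} over $K$ gives $\E|\phi_N^*-m_N|\le C$. \qed

\appendix
\section{Moments and the Harnack inequality}\label{app:A}
For $f\ge0$, an integer $T\ge1$ and a site $x$, set
\[
\|f\|_{T,x}:=\max_y\max_{0\le i\le T}\Big(\frac{i+1}T\Big)^{1/8}\frac{P_if(y)}{[y-x]_T}.
\]

\begin{lem}\label{lem:moments}
There are $c,C$ such that the following holds with $p=c\ell$. Let $t_0$ and $1\le T\le N\log N$ be integers, let $t_0\le t\le(t_0+T)\wedge N$, and put $i=\fl t-t_0$. Conditionally on $\kF_{t_0}$, for all $y$ and $0\le r\le T$,
\begin{align}
\E\,u_t(y)^2&\le C\Big(\frac T{i+1}\Big)^{1/4}[y-x]_T^2\,\|u_{t_0}\|_{T,x}^2,\label{eq:mom1}\\
\|P_r(u_t^2)(y)\|_{L^p}&\le C\Big(\frac T{i+1}\Big)^{1/4}\Big(\frac T{r+1}\Big)^\eta[y-x]_T^2\,\|u_{t_0}\|_{T,x}^2.\label{eq:mom2}
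\end{align}
\end{lem}
\begin{proof}
By linearity, assume $\|u_{t_0}\|_{T,x}=1$. Let $\mathcal A<\infty$ be the best constant in \eqref{eq:mom2} over all $t,r,y$. Write $\mathcal M$ for the right side of \eqref{eq:mom2} without the constant. Apply \eqref{eq:duhamel} with $g=p_r(\cdot-y)$. The first term is at most $C\mathcal M$.

In the second term, $(p_m^2*g,u_s^2)=\sum_zp_m(z)^2P_r(u_s^2)(y+z)$. By Minkowski's inequality, the $L^p$ norm of this term is at most
\[
\mathcal A\mathcal M\,\beta^2\sum_{m=0}^ip_{2m}(0)\big(1+C\sqrt{m/T}\big)\Big(\frac{i+1}{i+1-m}\Big)^{1/4}\le\mathcal A\mathcal M\,\beta^2(R_T+C).
\]
Note that $\beta^2(R_T+C)\le\hat\beta^2+o(1)$.

For the third term, use \eqref{eq:CS} and $P_mg\le C/(m+r+1)$. Its bracket has $L^{p/2}$ norm at most
\[
C\beta^2\mathcal A^2[y-x]_T^4\sum_{m=0}^i\frac1{m+r+1}\Big(\frac T{i+1-m}\Big)^{1/2}\Big(\frac T{m+1}\Big)^{2\eta}\le C\beta^2\mathcal A^2\mathcal M^2 .
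\]
For the last inequality, split the sum at $m=i/2$ and use $\sum_{m\ge0}(m+1)^{-2\eta}/(m+r+1)\le C(r+1)^{-2\eta}$.

Altogether,
\[
\mathcal A\le C+\big(\hat\beta^2+o(1)+C\beta\sqrt p\big)\mathcal A .
\]
If $c$ is small, this gives $\mathcal A\le C$. The proof of \eqref{eq:mom1} is the same with $r=0$ and expectations in place of $L^p$ norms. The third term then vanishes, and no factor $T^\eta$ is needed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:harnack}]
Outside an event of probability $N^{-22}$, we have $\beta|B_t(y)-B_{\fl t}(y)|\le C$ for all $t,y$. It is thus enough to treat integer $t$. Let $K$ be a large integer constant. Given $t,n,x$, put
\[
T_j:=K^jn,\qquad t_j:=t+n-T_j,\qquad\sn_j:=\|u_{t_j}\|_{T_j,x},\qquad\sz_j:=P_{T_j}u_{t_j}(x).
\]
Note that $\sz_j\le\sn_j$. Let $J_*$ be the first index $j\ge1$ with $t_j\le0$, so that $T_{J_*}\le KN$.

There are at most $N^{12}$ choices for all the parameters below. By \eqref{eq:mom2} and Markov's inequality, outside an event of probability $N^{-22}$ we have
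\begin{equation}\label{eq:star}
P_r(u_{t_j}^2)(y)\le C\Big(\frac{T_J}{r+1}\Big)^\eta[y-x]_{T_J}^2\,\sn_J^2
\end{equation}
for all $0\le j<J\le J_*$, $r\le T_J$ and $y$. Here $C$ does not depend on $K$.

\emph{Step 1: contraction.} We show that, for $K$ large and some $C_3=C_3(K)\ge1$,
\begin{equation}\label{eq:contract}
\sn_j\le C_3\sz_j+\tfrac14\sn_{j+1},\qquad1\le j<J_* .
\end{equation}
Write $T=T_j\ge K$ and $f=u_{t_j}$. By \eqref{eq:star} with $J=j+1$ and $(P_if)^2\le P_i(f^2)$, the term indexed by $(i,y)$ in $\|f\|_{T,x}$ is at most
\[
CK^{1/40}\Big(\frac{i+1}T\Big)^{1/10}\frac{[y-x]_{KT}}{[y-x]_T}\,\sn_{j+1}.
\]
For $K$ large, this is at most $\sn_{j+1}/4$ if $i+1\le T/K$ or if $|y-x|\ge K^{1/4}\sqrt T$.

In the remaining case, split the sum $P_if(y)=\sum_zp_i(z-y)f(z)$. If $z$ is active and $|z-x|\le2K^{1/4}\sqrt T$, then $p_i(z-y)\le CK/T\le C(K)p_T(z-x)$. These sites contribute at most $C(K)\sz_j$. By Cauchy--Schwarz and \eqref{eq:star}, the other sites contribute at most $Ce^{-c\sqrt K}K^\eta\sn_{j+1}$. This proves \eqref{eq:contract}, and we now fix $K$.

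Call $j\ge1$ \emph{good} if $\sn_j\le2C_3\sz_j$. The index $J_*$ is good, since $\sz_{J_*}=1$ and $\sn_{J_*}\le2$. If $j<J_*$ is not good, then $\sn_j\le\sn_{j+1}/2$ by \eqref{eq:contract}.

\emph{Step 2: slow decay from a good index.} Let $0\le j<J\le J_*$. Condition on $\kF_{t_J}$ and suppose that $J$ is good. Then $\sz_j/\sz_J$ has mean one, and its logarithm is a convex function of the disorder. By It\^o's isometry and \eqref{eq:mom1}, its variance is at most
\[
C\beta^2\sum_{T_j<m\le T_J}\frac1m\Big(\frac{T_J}{T_J-m+1}\Big)^{1/4}\le\frac{C(J-j)}\ell .
\]
Apply \eqref{eq:chen} with $p=\ell/\sqrt{J-j}$, and then Markov's inequality. Outside an event of probability $N^{-22}$, we obtain
\begin{equation}\label{eq:slow}
\sz_j\ge e^{-C\sqrt{J-j}}\,\sz_J\quad\text{whenever $J$ is good and $j<J$}.
\end{equation}

\emph{Step 3.} Let $J$ be the smallest good index. By Step 1 and \eqref{eq:slow},
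\[
e^{-C\sqrt J}\sz_J\le\sz_1\le\sn_1\le2^{1-J}\sn_J\le2^{2-J}C_3\sz_J .
\]
Hence $J\le C$. By \eqref{eq:slow} again, $\sn_J\le C\sz_0=CP_nu_t(x)$. Inserting this in \eqref{eq:star} with $j=0$ gives \eqref{eq:harnack}.
\end{proof}

\section{Proof of Lemma \ref{lem:ballot}}\label{app:B}
For $z>0$, let $\mathsf A(z):=\Ai'(z-\alpha)/\Ai(z-\alpha)$. Recall that $\Ai''(z)=z\Ai(z)$, that the zero at $-\alpha$ is simple, and that $\mathsf A(z)\sim-\sqrt z$ as $z\to\infty$. Hence
\begin{equation}\label{eq:airy}
\begin{gathered}
-C(1+z^{3/2})\le z\mathsf A(z)\le C-cz^{3/2},\\
cze^{-Cz^{3/2}}\le\Ai(z-\alpha)\le Cze^{-cz^{3/2}}.
\end{gathered}
\end{equation}
Let $k_*:=k_1-\ell^{2/3}$ and $z:=\mu_ky$. We use test functions of the form
\[
\psi(k,y)=\begin{cases}(\ell\mu_k)^{-1}\Ai(\mu_ky-\alpha)\,e^{Ay^2/\ell},&k<k_*,\\[2pt] G_k^{-3/2}\,y\,e^{-y^2/(2G_k)},&k\ge k_*.\end{cases}
\]
Here $A\ge0$ is a constant. The process $G$ is adapted and absolutely continuous, and satisfies $G_k\asymp S_k:=S+k_1-k$ for a parameter $S\ge1$.

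Let $\sW_k$ be the weight $\sW$ accumulated up to time $k$. Away from $k_*$, the drift of $\psi(k,Y_k)\sW_k$ is $\kD\psi\sW_k$, where
\[
\kD:=\frac{\partial_k\psi+\frac12\hat a\,\partial_y^2\psi}\psi+\frac\alpha2\sigma^2\mu^2-\theta'y .
\]
For $k<k_*$, the Airy equation, \eqref{eq:theta} and $\mu'/\mu=O(1/\ell)$ give
\begin{equation}\label{eq:D1}
\kD=\frac{\hat a-\sigma^2}2\mu^2(z-\alpha)+\frac{A\hat a}\ell\Big(2z\mathsf A(z)+1+\frac{2Ay^2}\ell\Big)+O\Big(\frac{1+z^{3/2}}\ell\Big),
\end{equation}
with an implied constant independent of $A$. The first term is at most $e+C\ell^{-4/3}(1+z^2)$ in absolute value. For $k>k_*$ we have $\partial_G\psi=\frac12\partial_y^2\psi$, and therefore
\begin{equation}\label{eq:D2}
\kD=\frac{G'+\hat a}2\Big(\frac{y^2}{G^2}-\frac3G\Big)-\theta'y+O(\ell^{-2/3}).
\end{equation}
We will also use the inequality $|\hat a-\sigma^2|\le S_k^{-1/3}+S_k^{1/3}e$.

\subsection*{Proof of \eqref{eq:crude}}
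Let $Y\ge0$. By \eqref{eq:theta}, if $h_*$ is large then
\[
-\int\theta'Y\le\frac\delta2Y_{k_1}+C\int h_k^{-2}|Y_k-Y_{k_1}|\,dk .
\]
The variables $|Y_k-Y_{k_1}|/\sqrt{h_k}$ have uniformly Gaussian tails, and $\int h^{-3/2}\le C$. By Jensen's inequality, the last integral has bounded exponential moments of every order. Since $\int\mu^2\le C\ell^{1/3}$, \eqref{eq:crude} follows.

\subsection*{Proof of \eqref{eq:ballotU}}
By \eqref{eq:crude} and H\"older's inequality, paths with $Y^j_{k_1}>\sqrt\ell$ for some $j$ contribute at most $e^{C\ell^{1/3}-c\sqrt\ell}$. Among the other paths, those that exceed $\ell^{0.7}$ have probability at most $e^{-c\ell^{0.4}}$. Both contributions are $o(\ell^{-2})$. It therefore suffices to prove, for integers $1\le i\le\sqrt\ell+1$, that
\begin{equation}\label{eq:core}
\begin{split}
E\prod_j\Big(\sW(Y^j)\,&\mathbf 1\{1\le Y^j\le\ell^{0.7}\text{ on }[k_0,k_1],\ Y^j_{k_1}\le i\}\Big)\\
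&\le C\prod_j\Big(i^{3/2}e^{3\delta i/8}\,Y_{k_0}^j\,\chi(k_1-k_0)\Big).
\end{split}
\end{equation}
Indeed, \eqref{eq:ballotU} follows on multiplying by $e^{-\delta(i-1)}$ and summing over $i$.

Take $S=2i/\delta$ and
\[
G_k:=S+\int_k^{k_1}(\sigma^2+Sh^{-2})+6S_k^{2/3}\Big(C_0+1-\int_{k_0}^ke\Big).
\]
Then $G\asymp S_k$. The quantity $\Delta:=-G'-\hat a$ satisfies
\[
Sh^{-2}+S_k^{-1/3}+2e\le\Delta\le Sh^{-2}+C(S_k^{-1/3}+S_k^{2/3}e),
\]
so that $\int\Delta/G\le C$.

The relative drift of $\prod_j\psi(k,Y_k^j)\sW_k(Y^j)$ is at most the sum over $j$ of
\[
\kD^+:=\kD+\tfrac e2(\partial_y\log\psi)^2,
\]
where the extra term accounts for the covariation. We bound $\kD^+$ for $1\le y\le\ell^{0.7}$.

For $k<k_*$, we have $|\partial_y\log\psi|\le C$ and $\ell^{-4/3}z^2\le o(1)\,\ell^{-1}z^{3/2}$. If $A$ is a large constant, \eqref{eq:D1} and \eqref{eq:airy} give $\kD^+\le C(e+1/\ell)$.

For $k>k_*$, we have $(\partial_y\log\psi)^2\le1+y^2/G^2$. By \eqref{eq:D2} and \eqref{eq:theta},
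\[
\kD^+\le\Big(-\frac{\Delta y^2}{4G^2}+\frac{Cy}{h^2}\Big)+\frac{3\Delta}{2G}+e+C\ell^{-2/3}.
\]
The term in parentheses is at most $CG^2/(\Delta h^4)$. This is at most $CSh^{-2}$ if $k_1-k\le S$, and at most $Ch^{-5/3}$ otherwise.

Thus $\kD^+$ is dominated by a nonnegative adapted process with integral at most $C+CS/h_*$, where $C$ does not depend on $h_*$. We fix $h_*$ so large that $CS/h_*\le\delta i/8$.

At time $k_*$ we have $G\asymp\mu^{-2}$, so $\psi(k_*,y)\le C\psi(k_*-,y)$ by \eqref{eq:airy}. At the initial time, $\psi(k_0,y)\le Cy\chi(k_1-k_0)$ for $y\le\ell^{0.7}$. At the final time, $\psi(k_1,y)\ge ci^{-3/2}e^{-\delta i/4}$ for $1\le y\le i$. Now \eqref{eq:core} follows by optional stopping when one of the $Y^j$ leaves $[1,\ell^{0.7}]$.

\subsection*{Proof of \eqref{eq:ballotL}}
Take $A=0$ and
\[
G_k:=S+\int_k^\ell\sigma^2-3S_k^{2/3}\Big(C_0+1-\int_0^ke\Big),
\]
where the constant $S$ is so large that $G\asymp S_k$. Then $0\le G'+\hat a\le C(S_k^{-1/3}+S_k^{2/3}e)$, and hence $\int(G'+\hat a)/G\le C$.

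Let $T$ be the exit time of $Y$ from $(0,\ell)$. Consider the process
\[
\mathcal L_k:=\frac{\psi(k,Y_k)}{\psi(0,Y_0)}\,\sW_k\,e^{-\int_0^k\kD}\,\Big(\frac{\psi(k_*-,Y_{k_*})}{\psi(k_*,Y_{k_*})}\Big)^{\mathbf 1_{k\ge k_*}},
\]
stopped at $T$. For fixed $N$ it is a bounded continuous martingale started from $1$. Let $\hat P$ be the measure with density $\mathcal L_\ell$. Under $\hat P$, the process $Y$ does not exit through $0$, and it has drift $\hat a\,\partial_y\log\psi$ before $T$. Since $y\,\partial_y\log\psi\le C$, the drift of $Y^2$ is at most $C$. Hence $\hat P(T\le\ell)\le C/\ell$.

For $k<k_*$, by \eqref{eq:airy}, the drift of $F=\cosh(\ell^{-1/3}Y)$ is at most $\ell^{-2/3}(C-cF)$. For $k>k_*$, the drift of $F=Y^2/G$ is
\[
\frac{3\hat a}G-(2\hat a+G')\frac{Y^2}{G^2}\le\frac{C-cF}{S_k}.
\]
In both ranges, $\hat E[F_k;T>k]$ therefore stays bounded. It follows that
\begin{equation}\label{eq:Ysq}
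\hat E[Y_k^2;T>k]\le C\min(S_k,\ell^{2/3}).
\end{equation}

By \eqref{eq:D1}, $\kD\ge-e-C(1+z^2)/\ell$ for $k<k_*$. By \eqref{eq:D2} and \eqref{eq:theta}, for $k>k_*$,
\[
\kD\ge-\frac{3(G'+\hat a)}{2G}-Cy\,(\ell^{-1}+S_k^{-2}).
\]
Using \eqref{eq:Ysq} and Markov's inequality, we find an event of $\hat P$-probability at least $1/2$ on which
\[
T>\ell,\qquad Y_\ell\le C,\qquad Y_{k_*}\le C\ell^{1/3},\qquad\int_0^\ell\kD\ge-C .
\]
On this event, \eqref{eq:airy} gives $\psi(k_*,Y_{k_*})\ge c\,\psi(k_*-,Y_{k_*})$. Also $\psi(\ell,\cdot)\le C$ and $\psi(0,Y_0)\ge cY_0/\ell$. Hence $\sW(Y)/\mathcal L_\ell\ge cY_0/\ell$ on this event, and integrating with respect to $\hat P$ proves \eqref{eq:ballotL}. \qed

\end{document}
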